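\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{On nematic liquid crystal flows with a free surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the planar Ericksen--Leslie equations with general Leslie stress and isotropic elasticity in a deep periodic layer, bounded by a free surface to which the director is strongly anchored. Surface tension may be present or absent. For initial data of any size, and without assuming that the surface is a graph, we prove that there is a unique global smooth solution in the class of immersed domains, and that the surface becomes flat as $t\to\infty$. In particular, corners, cusps and pinch-off never occur. An embedded solution can only end in a smooth splash, and this is excluded below an explicit energy. The proof combines maximal regularity in conformal variables with a virial identity obtained from holomorphic vector fields.
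\end{abstract}

\maketitle

\section{Introduction}
\noindent
This paper is concerned with the planar motion of a nematic liquid crystal that is bounded by a free surface. All quantities are $2\pi$-periodic in the horizontal direction. The unknowns are
\begin{itemize}
\item the free surface $\Gamma(t)$ and the region $\Omega(t)$ above it, which is filled by the fluid,
\item the velocity $v$ and the pressure $p_0$,
\item the director $d=(\cos(\theta+\theta_a),\sin(\theta+\theta_a))$, described by a real function $\theta$.
\end{itemize}
The constant $\theta_a$ is the anchoring angle. Tangential anchoring corresponds to $\theta_a=0$ and homeotropic anchoring to $\theta_a=\pi/2$.

Under strong anchoring the molecules meet the surface at a fixed angle. Every bend of the surface therefore distorts the director in the bulk, and the bulk responds with a force on the surface. With density and elastic constant scaled to one, the motion is governed by
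\begin{equation}\label{PDE}
\left\{
\begin{aligned}
D_tv&=\dv\Sigma,\qquad \dv v=0&&\text{in }\Omega(t),\\
\gamma_1N+\gamma_2\,d^\perp\cdot D(v)d&=\Delta\theta&&\text{in }\Omega(t),\\
(\cos\theta,\sin\theta)&=\tau,\qquad V=v\cdot\nu&&\text{on }\Gamma(t),\\
\Sigma\nu&=\pa_\tau\big(\sigma\tau-(\pa_\nu\theta)\nu\big)&&\text{on }\Gamma(t),
\end{aligned}\right.
\end{equation}
where $v$ and $\theta$ decay far from the surface. Here
\begin{itemize}
\item $\nu$ is the outer normal, $\tau=\nu^\perp$ the tangent, $V$ the normal velocity of $\Gamma(t)$, and $\sigma\ge0$ the surface tension;
\item $D_t=\pa_t+v\cdot\na$, $D(v)$ is the symmetric part of $\na v$, and $N=D_t\theta-\frac12\curl v$;
\item $\Sigma=-p_0I-\na\theta\otimes\na\theta+T_L$ is the stress, and, with $D=D(v)$,
\[
T_L=\alpha_1(d\cdot Dd)\,d\otimes d+\alpha_2N d^\perp\!\otimes d+\alpha_3N d\otimes d^\perp+\alpha_4D+\alpha_5Dd\otimes d+\alpha_6d\otimes Dd
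\]
is the Leslie stress.
\end{itemize}
The term $\pa_\tau((\pa_\nu\theta)\nu)$ is the force generated by the anchoring torque. It is dictated by the principle of virtual power, see \eqref{VP}. For the mechanics of nematic interfaces we refer to \cite{JB74,Rey00}.

We set $\gamma_1=\alpha_3-\alpha_2$ and $\gamma_2=\alpha_6-\alpha_5$, and we assume throughout that
\begin{equation}\label{pos}
\begin{gathered}
\gamma_1>0,\qquad \alpha_1+2\alpha_4+\alpha_5+\alpha_6>0,\\
4\gamma_1(2\alpha_4+\alpha_5+\alpha_6)>(\gamma_2+\alpha_2+\alpha_3)^2 .
\end{gathered}
\end{equation}

\begin{remark}
Condition \eqref{pos} says precisely that the dissipation of planar flows is positive definite. Parodi's relation $\gamma_2=\alpha_2+\alpha_3$ is not assumed.
\end{remark}

\noindent
On fixed domains the Ericksen--Leslie system has been studied extensively. We mention \cite{LLW10,HLW14} for global solutions in two dimensions, and \cite{HP17,HLW25} for strong solutions with general Leslie stress, obtained by maximal regularity. Much less is known when the boundary moves. Luo and Yu \cite{LY25} prove local well-posedness for an inviscid liquid crystal model with a free surface, and long-wave models of strongly anchored films are derived in \cite{LCAKT13}. We are not aware of any existence theorem for \eqref{PDE}, even for short times.

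The static problem was studied by Lin and Poon \cite{LP96} among convex shapes. Closest to our work is that of Geng and Lin \cite{GL22} on planar droplets with tangential anchoring. They discovered that finite elastic energy forces the boundary to be a chord-arc curve of Weil--Petersson type. For these curves and the associated Loewner energy, see \cite{TT06,VW20}. Such curves need not be $C^1$, so the energy alone gives no smoothness.

For Newtonian fluids with a free surface, global smooth solutions have been constructed near equilibrium, see for instance \cite{Bea84,GT13}. For large data the surface can touch itself while remaining smooth. This is the splash of \cite{CCFGG19,CS19}, see also \cite{GG26}. A global result for large data is available when the boundary is a damped beam that is constrained to be a graph \cite{GH16}. The basic regularity question for a viscous free surface is whether anything worse than a splash can happen.

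\medskip\noindent
We answer this question for \eqref{PDE}. The domain is allowed to overlap itself, so that the flow can be followed through a splash. Our main result is Theorem~\ref{thm: main}. For arbitrary initial data $v^0\in H^1$, $\theta^0\in H^2$ and $\Gamma^0\in H^{5/2}$ that satisfy the incompressibility and anchoring constraints, it shows the following.
\begin{itemize}
\item There is a unique solution. It exists for all time and is smooth for $t>0$.
\item The surface becomes flat as $t\to\infty$, however strongly it is overturned initially.
\item An embedded surface stays embedded unless it touches itself smoothly from outside the fluid.
\item If the initial energy is less than $\pi/2$, the surface is embedded for all $t>0$.
\end{itemize}
We do not claim that a splash is impossible at large energy. Gravity and anisotropic elasticity are not treated.

\medskip\noindent
There are three main difficulties. First, the boundary force is of third order in the position of the surface, and it has the same strength as the viscous stress. We use conformal variables, as is customary for water waves \cite{Wu97}. The anchoring condition then becomes linear, and \eqref{PDE} turns into a quasilinear parabolic equation in a fixed Hilbert space (Sections~\ref{sec: ref}--\ref{sec: local}).

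Second, the energy is critical for the scaling of the problem and does not control the Lipschitz character of the domain. In Section~\ref{sec: energy} we obtain an estimate of higher order whose constants nevertheless depend only on the energy. The director itself serves as the tangential vector field.

Third, the dissipation does not control the curvature of the surface, so concentration must be excluded by other means. We rescale, in the spirit of the bubbling analysis for the harmonic map flow \cite{Str85}, and test the equations with holomorphic vector fields. For these the viscous stress does no work and the elastic term is linear (Lemma~\ref{lem: virial}). This is carried out in Section~\ref{sec: global}. Two technical proofs are deferred to Appendices~\ref{app: A} and~\ref{app: B}.

\medskip\noindent
\textbf{Notation:} We identify $\R^2$ with $\C$ and write $\xi^\perp=i\xi$, $\na^\perp=(-\pa_2,\pa_1)$ and $[\na v]_{jk}=\pa_kv_j$. Moreover, $\T=\R/2\pi\mathbb Z$, $S=\T\times(0,\infty)$, and $\HH$ is the upper half-plane, with coordinate $z=x+iy$. The symbols $\na$ and $\Delta$ refer to the physical variables, and $\na_z$ and $\Delta_z$ to $z$. Unless stated otherwise, integrals extend over one period of $\Omega(t)$, $\|\cdot\|_r$ is the corresponding $L_r$-norm, and $\|\cdot\|=\|\cdot\|_2$. A solution is called smooth if $v$ and $\theta$ are smooth in time with values in $H^k$ for every $k$.

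\section{The reformulated system}\label{sec: ref}

\subsection*{The moving frame}
Let $e=(\cos\theta,\sin\theta)$, $n=e^\perp$, $\pa_e=e\cdot\na$ and $\pa_n=n\cdot\na$. On $\Gamma$ we have $e=\tau$ and $n=-\nu$. Hence \emph{integrating $\pa_e$ by parts produces no boundary term}. Double subscripts denote components of the Hessian, so that $\zeta_{en}=\na^2\zeta(e,n)$.

For a vector field $\varphi$ and a function $\chi$, put
\[
a(\varphi,\chi)=\Big(\tfrac12(e\cdot\pa_e\varphi-n\cdot\pa_n\varphi),\ \tfrac12(n\cdot\pa_e\varphi+e\cdot\pa_n\varphi),\ \chi-n\cdot\pa_e\varphi\Big).
\]
If $\varphi=\na^\perp\zeta$, then $n\cdot\pa_e\varphi=\zeta_{ee}$, and the first two entries are
\[
a_1(\zeta)=-\zeta_{en},\qquad a_2(\zeta)=\tfrac12(\zeta_{ee}-\zeta_{nn}).
\]
Since $v\in L_2$ is solenoidal, it has a periodic stream function, $v=\na^\perp\psi$. We abbreviate
\[
a=a(v,D_t\theta)=(a_1(\psi),a_2(\psi),m),\qquad m=D_t\theta-\psi_{ee}.
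\]
The tangent of a material curve rotates at the rate $n\cdot\pa_ev$. Therefore $m=0$ on $\Gamma$.

Let $T$ be the trace-free part of $T_L$. Put $D_1=d\cdot D(v)d$ and $D_2=d^\perp\cdot D(v)d$. Let $\tilde D_1,\tilde D_2$ be the same components of the trace-free part of $D(\varphi)$, and let $\tilde N=\chi-\frac12\curl\varphi$. Expanding $T_L$ gives
\begin{align*}
T:\na\varphi+(\gamma_1N+\gamma_2D_2)\chi
&=(\alpha_1+2\alpha_4+\alpha_5+\alpha_6)D_1\tilde D_1+(\gamma_1N+\gamma_2D_2)\tilde N\\
&\quad+\big((2\alpha_4+\alpha_5+\alpha_6)D_2+(\alpha_2+\alpha_3)N\big)\tilde D_2 .
\end{align*}
The triple $(\tilde D_1,\tilde D_2,\tilde N)$ is obtained from $a(\varphi,\chi)$ by a constant invertible matrix. By \eqref{pos}, the right side thus equals $s\cdot a(\varphi,\chi)$, where
\begin{equation}\label{B}
s=Ba,\qquad B\in\R^{3\times3}\text{ is constant},\qquad B\xi\cdot\xi\ge c|\xi|^2 .
\end{equation}
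The director equation becomes $s_3=\Delta\theta$, and comparing coefficients shows $Tn=\frac12(s_2e-s_1n)$. Finally, we write
\[
\Sigma=-pI+T+\Sigma_E,\qquad \Sigma_E=\tfrac12|\na\theta|^2I-\na\theta\otimes\na\theta,
\]
which defines a modified pressure $p$, and we set
\begin{equation}\label{q}
q=\sigma\pa_e\theta-\pa_e\pa_n\theta+\tfrac12\big((\pa_e\theta)^2-(\pa_n\theta)^2-s_1\big).
\end{equation}
Since $\pa_ee=(\pa_e\theta)n$ and $\pa_en=-(\pa_e\theta)e$, the momentum equation and the stress condition in \eqref{PDE} are equivalent to
\begin{equation}\label{strong}
D_tv+\na p=\dv T-\Delta\theta\,\na\theta\ \text{ in }\Omega,\qquad s_2=0,\quad p=q\ \text{ on }\Gamma .
\end{equation}

We shall use the identity
\begin{equation}\label{ibp}
\int\na\xi\cdot\na(\zeta_{ee})=-\int\na^2\xi\, e\cdot\na^2\zeta\, e+\int O(|\na\theta||\na\xi||\na^2\zeta|),
\end{equation}
in which the remainder is trilinear. It follows by integrating $\pa_e$ by parts in the term $\na\xi\cdot(\pa_e\na^2\zeta)e$.

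\begin{lemma}\label{lem: VP}
A smooth solution of \eqref{PDE} satisfies
\begin{equation}\label{VP}
\int\big[D_tv\cdot\varphi-p\dv\varphi+s\cdot a(\varphi,\chi)+\Sigma_E:\na\varphi+\na\theta\cdot\na\chi\big]+\sigma\int_\Gamma e\cdot\pa_e\varphi=0
\end{equation}
for all smooth decaying $\varphi,\chi$ with $\chi=n\cdot\pa_e\varphi$ on $\Gamma$. In particular,
\begin{equation}\label{weak}
\begin{aligned}
\int D_tv\cdot\na^\perp\zeta=\int\big[&\na^2\theta\, e\cdot\na^2\zeta\, e-s_1a_1(\zeta)-s_2a_2(\zeta)\\
&+\mathsf Q:\na^2\zeta-\sigma\na\pa_e\theta\cdot\na^\perp\zeta\big]
\end{aligned}
\end{equation}
whenever $\na\zeta\in H^1$. Here $\mathsf Q$ is a fixed quadratic form in $\na\theta$ whose coefficients are trigonometric polynomials in $\theta$. Conversely, for smooth functions obeying the other equations in \eqref{PDE}, identity \eqref{weak} implies \eqref{strong} for some $p$.
\end{lemma}

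\begin{proof}
Multiply the momentum equation by $\varphi$ and the director equation by $\chi$, and integrate by parts. The two boundary terms containing $\pa_n\theta$ cancel, which gives \eqref{VP}. Now take $\varphi=\na^\perp\zeta$ and $\chi=\zeta_{ee}$, and use \eqref{ibp} and $\int_\Gamma e\cdot\pa_e\varphi=\int\na\pa_e\theta\cdot\varphi$. This is \eqref{weak}.

Reversing these steps, we see that \eqref{weak} means
\[
\int F\cdot\na^\perp\zeta+\tfrac12\int_\Gamma s_2\,\pa_n\zeta=0,\qquad F=D_tv+\na q-\dv T+\Delta\theta\,\na\theta .
\]
We can prescribe $\pa_n\zeta$ on $\Gamma$ while making $\|\na\zeta\|$ arbitrarily small, so $s_2=0$ on $\Gamma$. Then $\curl F=0$ in $\Omega$ and $F\cdot e=0$ on $\Gamma$. Hence $F=-\na p_1$ with $p_1=0$ on $\Gamma$, and we take $p=q+p_1$.
\end{proof}

\subsection*{Conformal variables}
Let $\cA^k$ be the space of holomorphic functions in $H^k(S)$. Its elements have the form $\sum_{j\ge1}g_je^{ijz}$. For $g\in\cA^2$ and $f_*\in\C$, the map
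\[
f(z)=f_*+z-\int_z^{i\infty}(e^{g}-1)\,dz
\]
is an immersion with $f'=e^g$ and $f(z+2\pi)=f(z)+2\pi$. We put $w=|f'|$. By an \emph{immersed domain} $\Omega$ we mean $S$ equipped with the local Euclidean coordinates provided by $f$. Functions on $\Omega$ are identified with functions on $S$, and all the preceding formulas remain valid. We call $\Omega$ \emph{embedded} if $f$ is injective on $\overline\HH$. By the Riemann mapping theorem, the region above any smooth periodic simple curve is of this form.

The tangent angle of $\Gamma$ is $\im g$, and we understand the anchoring condition with this branch. It then reads
\begin{equation}\label{split}
\theta=\im g+\eta,\qquad \eta=0\ \text{ for }y=0 .
\end{equation}
We fix the parametrization by keeping $\re f_*$ constant. Then $V=v\cdot\nu$ is equivalent to $\pa_tf=bf'$, where $b$ is the periodic holomorphic function, bounded at infinity, with
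\begin{equation}\label{b}
\im b=w^{-1}v\cdot n=w^{-2}\psi_x\ \text{ for }y=0,\qquad \re b(i\infty)=0 .
\end{equation}
At fixed $z$ we have $D_t=\pa_t+\mathsf v\cdot\na_z$, where $\mathsf v=w^{-2}\na_z^\perp\psi-b$. Also $D_t\na\zeta=\na D_t\zeta-(\na v)^{\top}\na\zeta$. Since the Dirichlet integral is conformally invariant, \eqref{PDE} becomes the following system for $u=(\psi,\eta,g)$:
\begin{equation}\label{conf}
\left\{
\begin{aligned}
\pa_tg&=b'+bg',\\
\pa_t\eta&=\psi_{ee}+m-\im(b'+bg')-\mathsf v\cdot\na_z\theta,\\
\frac d{dt}\int_S\na_z\psi\cdot\na_z\zeta&=\ell(\zeta)+\int\na\psi\cdot\big[\na(\mathsf v\cdot\na_z\zeta)-(\na v)^{\top}\na\zeta\big].
\end{aligned}\right.
\end{equation}
Here $\zeta$ is a time-independent function on $S$, $\ell(\zeta)$ is the right side of \eqref{weak}, and $m$ is computed from $(Ba)_3=\Delta\theta$, which is possible since $B_{33}>0$. The position is recovered from $f_*'(t)=b(i\infty)$. By Lemma~\ref{lem: VP}, problems \eqref{PDE} and \eqref{conf} are equivalent for smooth solutions.

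\section{The linearized problem and maximal regularity}\label{sec: lin}
\noindent
Let $\cV=\{\psi:\na_z\psi\in H^1(S)\}/\R$, and
\[
X_1=\cV\times(H^2\cap H^1_0)(S)\times\cA^2,\qquad H=\big(\dot H^1(S)/\R\big)\times H^1_0(S)\times\cA^1 .
\]
For $u,\tilde u\in H$ we define $\theta,\tilde\theta$ by \eqref{split} and use the inner product
\[
(u|\tilde u)_H=\int_S\big(\na_z\psi\cdot\na_z\tilde\psi+\na_z\theta\cdot\na_z\tilde\theta+\eta\tilde\eta\big).
\]
The two summands in \eqref{split} are orthogonal for the Dirichlet integral. Hence the dual of $X_1$ with respect to the pivot space $H$ is $X_0=\cV'\times L_2(S)\times\cA^0$. We work with $L_8$ in time. The trace space is
\[
X_\gamma=(X_0,X_1)_{7/8,8}=(H,X_1)_{3/4,8}.
\]
For $u\in X_\gamma$ we have $\na_zu\in B^{3/4}_{2,8}(S)\subset L_2\cap L_4$, and $\eta$ and $g$ are bounded.

Each term in \eqref{conf} contains a derivative of $u$. We regard the term as linear in its factor of highest order, or in the function $\psi$ that defines $b$ or $\mathsf v$ if one of these occurs. In this way \eqref{conf} takes the form
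\begin{equation}\label{abstract}
\pa_tu+A(u)u=0,\qquad u(0)=u^0 .
\end{equation}

\begin{proposition}\label{pro: MR}
The map $A:X_\gamma\to\cL(X_1,X_0)$ is real analytic. For every $u^0\in X_\gamma$, the operator $A(u^0)$ has maximal $L_8$-regularity on bounded intervals.
\end{proposition}

\begin{proof}
In this proof all norms are taken on $S$, and constants may depend on $u^0$. Let $w=e^{\re g^0}$, $\hat e=e^{i\eta^0}$ and $\hat n=i\hat e$. The physical Hessian components of a function $\xi$ are the components of
\[
\hat\na^2\xi:=w^{-2}\na_z^2\xi
\]
in the frame $(\hat e,\hat n)$, up to terms $O(|(g^0)'||\na_z\xi|)$. From \eqref{b}, the trace theorem and $H^{1/2}(S)\subset L_4(S)$, we get $\|b'\|\le C\|u\|_{X_1}$ and
\[
\|\na_zu\|_4+\|b-b(i\infty)\|_4+|b(i\infty)|\le C|u|_*,\qquad |u|_*:=\|u\|_{X_1}^{1/2}\|u\|_H^{1/2}.
\]
By H\"older's inequality, every term in \eqref{conf} is a bounded multilinear expression in these quantities. Its coefficients are entire functions of $\eta^0$, $\re g^0$ and $\im g^0$. This proves the first assertion. It also shows that $\langle A(u^0)u,\tilde u\rangle$ differs from
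\begin{align*}
\mathfrak a(u,\tilde u)&=\int_Sw^2\big[s_1a_1(\tilde\psi)+s_2a_2(\tilde\psi)-\hat\na^2\theta\,\hat e\cdot\hat\na^2\tilde\psi\,\hat e\big]\\
&\quad+\int_S(\psi_{ee}+m)\Delta_z\tilde\theta+\int_\T\pa_x(w^{-2}\psi_x)\,\tilde\theta_y\,dx
\end{align*}
by at most $C(|u|_*\|\tilde u\|_{X_1}+\|u\|_{X_1}|\tilde u|_*)$. In $\mathfrak a$, all Hessians are replaced by $\hat\na^2$, including those in $a$, $s$ and $m$. The last integral is the pairing of $H^{-1/2}(\T)$ with $H^{1/2}(\T)$. It arises from the two terms containing $b'$ by Green's formula.

For $\tilde u=u$, the terms without $s$ or $m$ cancel to leading order. Indeed, let $P_1=\hat n\cdot\na_z\theta$ and $P_2=w^{-2}\hat e\cdot\na_z\psi$, which belong to $H^1(S)$. Up to an error $O(|u|_*\|u\|_{X_1})$, the two bulk terms add up to
\[
-\int_S\det(\na_zP_1,\na_zP_2)=-\int_\T P_1\,\pa_xP_2\,dx=-\int_\T\theta_y\,\pa_x(w^{-2}\psi_x)\,dx,
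\]
since $\hat e=1$ for $y=0$. As $\Delta_z\theta=w^2s_3$, we obtain from \eqref{B}
\begin{equation}\label{coer1}
\mathfrak a(u,u)\ge c\|a\|^2-C|u|_*\|u\|_{X_1}.
\end{equation}
By Korn's inequality, $\|\psi\|_\cV+\|\Delta_z\theta\|\le C(\|a\|+\|u\|_H)$.

To control $g$ we add a cross term, as in Kawashima's method of compensating functions \cite{SK85}. Define a bounded self-adjoint operator $K$ on $H$ by
\[
(Ku|\tilde u)_H=\int_S\big(\na_z\theta\cdot\na_z\tilde\psi+\na_z\psi\cdot\na_z\tilde\theta\big).
\]
Then $Ku=(\theta,\eta^\flat,g^\flat)$, where $(1-\Delta_z)\eta^\flat=-\Delta_z\psi$ and $\im g^\flat-\psi$ is constant for $y=0$. Thus $\|(\eta^\flat,g^\flat)\|_{H^2}\le C\|\psi\|_\cV$, and $K\in\cL(X_1)$. It follows that
\[
-\mathfrak a(u,Ku)\ge c\|\na_z^2\theta\,\hat e\|^2-C\big(\|a\|\|\na_z^2\theta\|+\|a\|^2+\|\psi\|_\cV^2\big).
\]
Moreover, $|\na_z^2\theta|\le C(|\na_z^2\theta\,\hat e|+|\Delta_z\theta|)$ and $\|(\eta,g)\|_{H^2}\le C(\|\na_z^2\theta\|+\|u\|_H)$. For small $\ve>0$, the operator $J=1-\ve K$ is positive definite on $H$ and invertible on $X_1$, and together with \eqref{coer1} we find
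\[
\langle A(u^0)u,Ju\rangle\ge c\|u\|_{X_1}^2-C\|u\|_H^2 .
\]

In the complexified spaces, $\lambda u+A(u^0)u=F$ is equivalent to
\[
\lambda(u|J\tilde u)_H+\langle A(u^0)u,J\tilde u\rangle=\langle F,J\tilde u\rangle,\qquad\tilde u\in X_1.
\]
For large $\re\lambda$, the Lax--Milgram lemma gives a unique solution with $\|u\|_{X_1}\le C\|F\|_{X_0}$. The equation then gives $|\lambda|\|u\|_{X_0}\le C\|F\|_{X_0}$. So $-A(u^0)$ generates an analytic semigroup on $X_0$. In a Hilbert space this implies maximal $L_r$-regularity for all $1<r<\infty$, by \cite{dS64}.
\end{proof}

\section{Local existence and regularity of solutions}\label{sec: local}

\begin{theorem}\label{thm: local}
For every $u^0\in X_\gamma$, problem \eqref{abstract} has a unique maximal solution
\[
u\in H^1_{8,\rm loc}([0,t_+);X_0)\cap L_{8,\rm loc}([0,t_+);X_1)\subset C([0,t_+);X_\gamma).
\]
If $t_+<\infty$, then $u(t)$ has no limit in $X_\gamma$ as $t\to t_+$. On $(0,t_+)$ the solution is smooth and solves \eqref{PDE}.
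\end{theorem}

\begin{proof}
The first two assertions hold for every equation \eqref{abstract} in which $A$ is locally Lipschitz on $X_\gamma$ and each $A(u^0)$ has maximal regularity, see \cite[Theorem 5.1.1, Corollary 5.1.2]{PS16}.

For regularity in $t$ and $x$ we use the parameter trick, see \cite{Ang90} and \cite[Section 5.2]{PS16}. System \eqref{conf} is invariant under translations in $x$, and $\pa_x\in\cL(X_1,X_0)$. Thus $\tilde u(t,z)=u(\lambda t,z+\mu t)$ is the solution of
\[
\pa_t\tilde u+\lambda A(\tilde u)\tilde u=\mu\pa_x\tilde u,\qquad\tilde u(0)=u^0.
\]
By maximal regularity and the implicit function theorem, $\tilde u$ depends analytically on $(\lambda,\mu)$ near $(1,0)$, on any compact subinterval of $[0,t_+)$. Hence $\pa_t^j\pa_x^ku\in C((0,t_+);X_1)$ for all $j,k$. In particular, the holomorphic functions $g$ and $b$ are smooth up to the boundary.

Let $\cT^k$ be the set of functions all of whose derivatives in $(t,x)$ belong to $C((0,t_+);H^k(S))$. For $k\ge1$ these functions are bounded, and they are multipliers of $\cT^j$ for $j\le k$. We know that $\na_z\psi,\na_z\eta\in\cT^1$. Suppose that they belong to $\cT^k$. Then $D_t\theta\in\cT^k$ as well.

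Test functions with compact support in $S$ show that $\curl(D_tv-\dv T+\Delta\theta\na\theta)=0$. We regard $T$ as a linear function of $\na v$ and $D_t\theta$. In the variable $z$ this equation has the form
\[
\pa_y^2(\mathsf c\,\psi_{yy}+R_0)=\pa_yR_1+R_2,\qquad R_0\in\cT^k,\quad R_1,R_2\in\cT^{k-1}.
\]
Here $\mathsf c$ is a smooth function of $(\eta,g)$. It is positive by \eqref{B}, because $a(\na^\perp\zeta,0)$ determines $\na^2\zeta$. Since $\psi_{yy}\in\cT^{k-1}$, this ordinary differential equation in $y$ gives $\psi_{yy}\in\cT^k$. Then $\Delta\theta=s_3$ gives $\eta_{yy}\in\cT^k$. So $\na_z\psi,\na_z\eta\in\cT^{k+1}$, and the assertion follows by induction and Lemma~\ref{lem: VP}.
\end{proof}

\section{Energy dissipation and a priori estimates}\label{sec: energy}
\noindent
Let $u$ be the maximal solution. Its energy is
\[
E(t)=\frac12\int\big(|v|^2+|\na\theta|^2\big)+\sigma\big(|\Gamma(t)|-2\pi\big),
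\]
where $|\Gamma(t)|\ge2\pi$ is the length of one period. Taking $(\varphi,\chi)=(v,D_t\theta)$ in \eqref{VP} gives
\begin{equation}\label{energy}
\frac d{dt}E(t)=-\int Ba\cdot a\le-c\|a\|^2 .
\end{equation}
By the orthogonality in \eqref{split},
\begin{equation}\label{WP}
\|g'\|_{L_2(S)}^2\le\|\na\theta\|^2\le2E(0).
\end{equation}
This is the Weil--Petersson condition. In the rest of this section and in the appendices, constants depend only on $E(0)$ and the coefficients in \eqref{PDE}. We put $\delta(z)=\min(y,1)\,w(z)$.

\begin{lemma}\label{lem: geo}
The following hold at every time.
\begin{enumerate}
\item[(a)] $2y|g'(z)|\le(2E(0)/\pi)^{1/2}$, and for every $\ve>0$,
\[
\frac{w(z)}{w(\tilde z)}\le C_\ve\Big(1+\frac{|z-\tilde z|}{\min(y,\tilde y)}\Big)^\ve,\qquad z,\tilde z\in\HH .
\]
Moreover, $|g|\le C$ for $y\ge1$, and $f$ maps a neighborhood of $z$ injectively onto the disc of radius $c\,\delta(z)$ about $f(z)$.
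\item[(b)] $\|\xi\|\le C(\|\na\xi\|_1+\|\xi\|_1)$ for functions $\xi$, and $\|\na\varphi\|\le C\|D(\varphi)\|$ for vector fields $\varphi$.
\item[(c)] The $C^{1/4}(\T)$-seminorm of $\xi(\cdot,0)$ is at most $C\|\na\xi\|_4$. For $z\in S$ and $0<\lambda\le c$ there is $\tilde z\in S$ with $\delta(\tilde z)\ge c\lambda$ and $|\xi(z)-\xi(\tilde z)|\le C\lambda^{1/2}\|\na\xi\|_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix~\ref{app: A}.
\end{proof}

We write $p_1=p-q$, which vanishes on $\Gamma$, and
\[
U=(v,\na\theta),\qquad\Lambda=\|U\|_4^4,\qquad Y=\|\na U\|^2,\qquad Z=\|\na^2U\|^2 .
\]

\begin{proposition}\label{pro: high}
There is a function $M\in C^1((0,t_+))$, comparable to $1+Y$, such that
\begin{equation}\label{high}
M'+cZ\le C(1+\Lambda^2),\qquad c\Lambda\le M\le C(1+\Lambda+Z^{1/2}).
\end{equation}
Moreover,
\begin{equation}\label{high2}
\|\na p_1\|\le C(Z^{1/2}+M),\qquad|\Lambda'|\le CM(Z^{1/2}+M).
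\end{equation}
\end{proposition}

\begin{proof}
See Appendix~\ref{app: B}.
\end{proof}

Estimate \eqref{high} does not by itself prevent blow-up. The additional ingredient is the following virial identity.

\begin{lemma}\label{lem: virial}
Let $h(z)=h_0e^{ijz}$ with $h_0\in\C$ and $j\ge1$, and let $\varphi=-\int_z^{i\infty}hf'\,dz$. Then
\begin{equation}\label{virial}
\re\int_Sg'\,\overline{h'}\,dx\,dy+\sigma\int_\Gamma\re h=2\int p\re h-\frac d{dt}\int v\cdot\varphi+\int v\cdot D_t\varphi,
\end{equation}
where
\begin{equation}\label{Dphi}
D_t\varphi=hv+\int_z^{i\infty}h'\,\pa_tf\,dz .
\end{equation}
The same holds for $h(z)=h_0(z-\bar z_0)^{-10}$, $z_0\in\HH$, if the integrals in \eqref{virial} are taken over all periods.
\end{lemma}

\begin{proof}
The field $\varphi$ is a holomorphic function of the physical variable, with derivative $h$. Thus $\na\varphi$ is the sum of the dilation $(\re h)I$ and an infinitesimal rotation with rate $\im h$. For $\chi=\im h$ this gives
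\[
a(\varphi,\chi)=0,\qquad\Sigma_E:\na\varphi=0,\qquad\dv\varphi=2\re h,\qquad e\cdot\pa_e\varphi=\re h .
\]
Since $\chi$ is harmonic and $\eta$ vanishes on $\Gamma$, we have $\int\na\theta\cdot\na\chi=\re\int_Sg'\overline{h'}$. So \eqref{virial} is \eqref{VP}. Finally, $D_t\varphi=\pa_t\varphi+h(v-\pa_tf)$, and an integration by parts in $\pa_t\varphi$ gives \eqref{Dphi}. For the second choice of $h$, its decay justifies the same computation on $\HH$.
\end{proof}

\section{Global existence and long-time behavior}\label{sec: global}

\begin{proposition}\label{pro: bound}
For every $t_0\in(0,t_+)$, the function $M$ is bounded on $[t_0,t_+)$. This includes the case $t_+=\infty$.
\end{proposition}

\begin{proof}
Suppose not. We pass to subsequences without mention.

\smallskip\noindent
\emph{Step 1: choice of times.} Choose $t_k\to t_+$ such that
\[
r_k^{-2}:=M(t_k)=\max_{[t_0,t_k]}M\to\infty .
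\]
Then $M'(t_k)\ge0$. By \eqref{high}, $Z\le C(1+\Lambda^2)$ at $t_k$, and so $\Lambda(t_k)\ge cr_k^{-2}$. On $I_k=[t_k-2r_k^2,t_k]$, estimates \eqref{high} and \eqref{energy} give
\[
\int_{I_k}Z\,dt\le Cr_k^{-2},\qquad\int_{I_k}\|a\|^2\,dt\to0 .
\]
By \eqref{high2}, a bound $\Lambda\ge cr_k^{-2}$ persists on $[t_k-c'r_k^2,t_k]$ for some $c'\in(0,1)$. In this interval we choose $t_k'$ with $Z(t_k')\le Cr_k^{-4}$ and $r_k\|a(t_k')\|\to0$.

We move $t_k'$ to $t=0$ and measure lengths in units of $r_k$ and time in units of $r_k^2$. Thus $v$, $p$ and $\sigma$ are replaced by $r_kv$, $r_k^2p$ and $r_k\sigma$, and the equations keep their form. Put $\kappa=\|\na v\|+\|v\|_4$. Lemma~\ref{lem: geo}(b) gives $\|\na v\|\le C\|a\|$ and $\|v\|_4^2\le C(\|\na v\|+r_k)$. Together with \eqref{q} and \eqref{high2}, we obtain
\begin{equation}\label{resc}
\sup_{[-1,0]}\big(\|U\|+\|q\|\big)+\int_{-1}^0\|\na p_1\|^2dt\le C,\qquad\int_{-1}^0\big(\|a\|^2+\kappa^2\big)dt\to0 .
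\end{equation}
Applying Lemma~\ref{lem: geo}(b) also to $|\na U|^2$, we have at $t=0$
\begin{equation}\label{resc0}
\|\na\theta\|_4\ge c,\qquad\|\na^2\theta\|_4\le C,\qquad\|\Delta\theta\|\to0 .
\end{equation}

\smallskip\noindent
\emph{Step 2: choice of points.} At $t=0$ we have $\sup|\na\theta|\ge c$, because $\|\na\theta\|\le C$. Lemma~\ref{lem: geo}(c), with $\lambda$ a small multiple of $r_k$, provides $z_k=x_k+iy_k$ such that $|\na\theta(z_k)|\ge c$ and, in the original units, $\delta(z_k)\ge cr_k$.

We claim that $\delta(z_k)\le Cr_k$. Otherwise, by Lemma~\ref{lem: geo}(a), the rescaled domains contain discs about $z_k$ whose radii tend to infinity. By \eqref{resc0}, $\na\theta$ then converges locally uniformly to a nonzero harmonic field in $L_2(\R^2)$, which is impossible. Since $\delta(z)\ge c\min(y,1)^2$, it follows that $y_k\to0$.

We now parametrize the rescaled domains by
\[
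F_k(t,z)=r_k^{-1}\big(f(t_k'+r_k^2t,\,x_k+y_kz)-f(t_k',z_k)\big),\qquad G_k=\log F_k',
\]
where $|\im G_k(0,i)|\le\pi$. The period in $z$ is $L_k=2\pi/y_k\to\infty$, and $G_k(0,i)$ is bounded. From now on, $w=|F_k'|$ and $b=\pa_tF_k/F_k'$.

\smallskip\noindent
\emph{Step 3: the limit does not move.} Let $\rho(z)=(1+|z|)(1+1/y)$. Consider the largest interval $[t_1,0]\subset[-1,0]$ on which $|G_k(t,i)-G_k(0,i)|\le1$. There Lemma~\ref{lem: geo}(a) gives
\begin{equation}\label{wb}
w+w^{-1}\le C_\ve\rho^\ve\quad\text{for every }\ve>0 .
\end{equation}
The boundary value of $\im b$ is the trace of $\xi=\im(v/F_k')$, and
\[
|\xi|+|\na_z\xi|\le C\big(|\na v|+w^{-1}|v|(1+|G_k'|)\big).
\]
We integrate over $(-R,R)\times(0,1)$, recalling that the physical area element is $w^2dx\,dy$. H\"older's inequality, \eqref{WP} and \eqref{wb} yield
\[
\int_{-R}^R|\im b(x)|\,dx\le C\kappa R^{7/8},\qquad1\le R\le L_k/2 .
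\]
In the Schwarz formula
\[
b(z)=\frac1{L_k}\int_{-L_k/2}^{L_k/2}\im b(\tilde x)\cot\frac{\pi(\tilde x-z)}{L_k}\,d\tilde x
\]
the kernel is bounded by $C\rho(z)/(1+|\tilde x|)$, since the distance from $\tilde x-z$ to $L_k\mathbb Z$ is at least $\max(y,|\tilde x|-|z|)$. Summing over dyadic $R$, we get
\begin{equation}\label{Ft}
|b|\le C\kappa\rho,\qquad|\pa_tF_k|\le C_\ve\kappa\rho^{1+\ve}.
\end{equation}
By Cauchy's estimate, $|\pa_tG_k|=|b'+bG_k'|\le C\kappa$ on compact subsets of $\HH$. In view of \eqref{resc}, $t_1=-1$ for large $k$. Moreover, $F_k$ and $G_k$ converge locally uniformly in $\HH$, uniformly in $t$, to functions $F$ and $G=\log F'$ that do not depend on $t$. By \eqref{WP}, $G'\in L_2(\HH)$.

\smallskip\noindent
\emph{Step 4: the limit is not flat.} At $t=0$ the functions $\eta$ vanish on $\R$ and have bounded Dirichlet integral over a period. By \eqref{resc0}, $\Delta_z\eta=w^2\Delta\theta\to0$ in $L_{2,\rm loc}(\HH)$. Their weak limit is harmonic, vanishes on $\R$ and has finite Dirichlet integral, so it is zero by reflection. Since $\na\theta$ converges uniformly near $i$, Step 2 gives
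\begin{equation}\label{nontriv}
|G'(i)|=\lim_{k\to\infty}(w|\na\theta|)(0,i)>0 .
\end{equation}

\smallskip\noindent
\emph{Step 5: the pressure disappears.} By \eqref{resc} and Hardy's inequality, $wq$ and $p_1/y$ are bounded in $L_2(dt\,dx\,dy)$ over a period. On bounded sets they converge weakly to functions $P_1,P_2\in L_2((-1,0)\times\HH)$. Thus $p$ converges weakly, locally in $\HH$, to
\[
p_\infty=P_1/|F'|+yP_2.
\]
Near any point of $\HH$ the maps $F_k(t,\cdot)$ are coordinate systems that converge smoothly, uniformly in $t$. In these coordinates,
\[
\na p=-\pa_tv-v\cdot\na v+\dv T-s_3\na\theta\to0
\]
in the sense of distributions, by \eqref{resc}. So $p_\infty$ depends only on $t$. Now $\min(1,|F'|)\,p_\infty$ is square integrable on the strip $1<y<2$, whereas $\min(1,|F'|)$ is not, by \eqref{wb}. Hence $p_\infty=0$.

\smallskip\noindent
\emph{Step 6: the limit is flat.} We apply Lemma~\ref{lem: virial} to the rescaled solutions, with $h=h_0(z-\bar z_0)^{-10}$. We multiply \eqref{virial} by $\beta\in C_c^\infty((-1,0))$ with $\int\beta\,dt=1$, and integrate in time. The set $\{|z|<R\}$, $R\ge1$, meets at most $CR$ periods. So the decay of $h$ makes the tails of all the integrals below small, uniformly in $k$.

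Integrating along vertical rays and using \eqref{wb}, \eqref{Ft} and \eqref{Dphi}, we find
\[
|\varphi|\le C(1+|z|)^{-8},\qquad|D_t\varphi-hv|\le C_\ve\kappa\,(1+|z|)^{-8}(1+1/y)^\ve .
\]
Hence $|\int v\cdot\varphi|\le C\kappa$ and $|\int v\cdot D_t\varphi|\le C\kappa^2$, and the last two terms in \eqref{virial} do not contribute in the limit. The term with surface tension is $O(r_k)$, because
\[
\int_\Gamma|h|=-\int\dv(|h|n)\le\int\big(|\na h|+|h||\na\theta|\big)\le C .
\]
In the pressure term, $wq$ and $p_1/y$ are paired with $w\re h$ and $yw^2\re h$. These converge in $L_2$ by \eqref{wb}, so the term tends to zero by Step 5. As $h_0\in\C$ is arbitrary, we conclude that
\[
\int_\HH G'(z)\,(\bar z-z_0)^{-11}dx\,dy=0\quad\text{for all }z_0\in\HH .
\]
By the reproducing formula $G'(z_0)=-\frac1\pi\int_\HH G'(z)(\bar z-z_0)^{-2}dx\,dy$, the ninth derivative of $G'$ vanishes. A polynomial in $L_2(\HH)$ is zero. This contradicts \eqref{nontriv}.
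\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm: main}
Assume \eqref{pos}, and let $\sigma\ge0$ and $\theta_a\in\R$. Let $u^0\in X_\gamma$. In particular, $u^0$ may be any element of $X_1$.
\begin{enumerate}
\item[(a)] The unique solution of Theorem~\ref{thm: local} is global. It is a smooth solution of \eqref{PDE} for $t>0$, and
\[
\sup_{t\ge1}\big(\|v\|_{H^1}+\|\na\theta\|_{H^1}+\|g\|_{\cA^2}\big)<\infty .
\]
\item[(b)] $\sup_S|f'-1|+\|v\|_4+\|\na\theta\|_4\to0$ as $t\to\infty$. Thus $\Gamma(t)$ is eventually a graph, and its slope tends to zero uniformly.
\item[(c)] Let $\Omega(0)$ be embedded. Then either $\Omega(t)$ is embedded for all $t$, or there is a first time at which it is not. At that time $f$ is injective in $\HH$, and the smooth curve $\Gamma$ touches itself from outside the fluid.
\item[(d)] If $E(0)<\pi/2$, then $\Omega(t)$ is embedded for all $t>0$.
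\end{enumerate}
\end{theorem}

\begin{proof}
(a) The following bounds are uniform on $[t_0,t_+)$. By Proposition~\ref{pro: bound}, $Y$ and $\Lambda$ are bounded. By Lemma~\ref{lem: geo}(c), the function $\im g(\cdot,0)=\theta(\cdot,0)$, which has mean zero, is bounded in $C^{1/4}(\T)$. Conjugation preserves this space, so $g$ and $w^{\pm1}$ are bounded.

Consequently $\na_z\psi$ and $\na_z\theta$ are bounded in $L_2\cap L_4(S)$. Since $\im g$ is the harmonic extension of the trace of $\theta$, the function $g'$ is bounded in $L_4(S)$. The chain rule now bounds $\na_z^2\psi$ and $\na_z^2\theta$ in $L_2(S)$. Hence $g$ is bounded in $\cA^2$ and $\na_z\eta$ in $H^1(S)$. By \eqref{conf}, these bounds imply that $\pa_tu$ is bounded in $X_0$.

If $t_+<\infty$, then $u$ is Lipschitz in $X_0$, which also bounds $\|\eta\|_{L_2}$. So $u$ is bounded in $X_1$, and by interpolation it converges in $X_\gamma$. This contradicts Theorem~\ref{thm: local}.

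\smallskip\noindent
(b) Let $t_k\to\infty$, and translate $[t_k-1,t_k]$ to $[-1,0]$. Then \eqref{resc} holds without rescaling. By (a) and \eqref{b},
\[
\|b-b(i\infty)\|_{H^1(S)}+|b(i\infty)|+\|\pa_tg\|_{L_2(S)}\le C\kappa.
\]
The embedding $\cA^2\subset\cA^0$ is compact. Along a subsequence, $g$ therefore converges in $H^1\cap W^1_4(S)$, uniformly in $t$, to some $g_\infty\in\cA^2$ that does not depend on $t$. As in Step 5, $p$ converges weakly to a function $p_\infty(t)$. With $\beta$ as in Step 6, let $\bar p=\int\beta p_\infty\,dt$.

We use \eqref{VP} with $\chi=0$ and $\varphi=(0,\phi(y/R))$, where $\phi=1$ near $0$ and $\phi=0$ on $[1,\infty)$. Then $\int\dv\varphi=-2\pi$, and the boundary term vanishes. After integration against $\beta$, the terms containing $v$ and $s$ tend to zero. The term containing $\Sigma_E$ is $O(1/R)$. Letting $R\to\infty$, we find $\bar p=0$.

Passing to the limit in \eqref{virial} now gives
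\[
\re\int_Sg_\infty'\overline{h'}+\sigma\int_\T e^{\re g_\infty}\re h\,dx=0
\]
for $h=h_0e^{ijz}$, and by density for $h=g_\infty$. Since $\re g_\infty$ has mean zero,
\[
\int_S|g_\infty'|^2+\sigma\int_\T(e^{\re g_\infty}-1)\re g_\infty\,dx=0 .
\]
Both terms are nonnegative, so $g_\infty=0$. Thus $g(t)\to0$ in $W^1_4(S)$, and hence uniformly.

Next, $\|\na_z^2\eta\|_{L_2(S)}=\|\Delta_z\eta\|_{L_2(S)}\le C\|a\|$. By interpolation and \eqref{resc}, it follows that $\int_{-1}^0\Lambda\,dt\to0$. By \eqref{high} and \eqref{high2}, $\Lambda'$ is bounded in $L_2((-1,0))$. Therefore $\Lambda(t_k)\to0$.

\smallskip\noindent
(c) The immersions $f(t)$ depend continuously on $t$ in $C^1$, and embeddedness is an open condition. At the first time at which it fails, $f$ is injective in $\HH$ by Hurwitz's theorem. As $f$ is open in $\HH$, an interior point and a boundary point cannot have the same image. So two boundary points meet, and the adjacent portions of fluid are disjoint.

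\smallskip\noindent
(d) We use the extension from the univalence criterion of Becker and Pommerenke \cite{BP84}. For $\im z<0$ put $f(z)=f(\bar z)+(z-\bar z)f'(\bar z)$. This gives a $C^1$-map of $\C$, and in the lower half-plane
\[
\pa_zf=f'(\bar z),\qquad\pa_{\bar z}f=(z-\bar z)f''(\bar z).
\]
If $E(0)<\pi/2$, then $|\pa_{\bar z}f|<|\pa_zf|$ by Lemma~\ref{lem: geo}(a). Also $f(z)-z$ is bounded. Thus $f$ is a proper local diffeomorphism of $\C$, and hence injective.
\end{proof}

\appendix

\section{Auxiliary results}\label{app: A}

\begin{proof}[Proof of Lemma~\ref{lem: geo}]
(a) For $g=\sum g_je^{ijz}$, estimate \eqref{WP} reads $\pi\sum j|g_j|^2\le2E(0)$. Since
\[
\sum_{j\ge1}je^{-2jy}=(2\sinh y)^{-2},
\]
the Cauchy--Schwarz inequality gives the bounds for $g'$ and $g$. In the same way, with $y_0=\min(y,\tilde y)$,
\[
|g(z)-g(\tilde z)|^2\le C\sum_{j\ge1}\frac{\min(1,j|z-\tilde z|)^2}{j}\,e^{-2jy_0}\le C+C\log\Big(1+\frac{|z-\tilde z|}{y_0}\Big).
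\]
Taking square roots and using Young's inequality, we obtain the bound for $w$. Finally, $|f'/f'(z)-1|\le\frac12$ on the disc of radius $c\min(y,1)$ about $z$, which implies the last assertion.

\smallskip\noindent
(b) We use a chain argument of the kind familiar from John domains, cf.\ \cite{Boj88}. Consider the boxes $Q=I\times(|I|,2|I|)$, where $I\subset\T$ is a dyadic arc. They form a tree with root $Q_0=\T\times(2\pi,4\pi)$. Let $\hat Q$ be the union of $Q$ and its parent, with $\hat Q_0=Q_0$. Let $\delta_Q=|I|\,w(z_Q)$, where $z_Q$ is the center of $Q$. By (a), $w$ is comparable to $w(z_Q)$ on $\hat Q$. If $Q$ lies $j$ generations below a box $P$, then (a) with $\ve=\frac14$ gives
\begin{equation}\label{tree}
\delta_Q\le C2^{-3j/4}\delta_P .
\end{equation}
So the $2^j$ boxes of that generation have total physical area at most $C2^{-j/2}\delta_P^2$.

Let $\xi_Q$ be the mean of $\xi$ on $Q$, and let $o_Q=\inf_{c\in\R}\|\xi-c\|_{L_2(\hat Q)}$, both with respect to the physical area. If $Q^j$ is the $j$-th ancestor of $Q$, then on $Q$
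\[
|\xi-\xi_{Q_0}|\le|\xi-\xi_Q|+C\sum_{j\ge0}o_{Q^j}/\delta_{Q^j}.
\]
As a function on $\{y<4\pi\}$, the $j$-th summand has squared $L_2$-norm at most $C2^{-j/2}\sum_Po_P^2$. Minkowski's inequality gives
\begin{equation}\label{chain}
\|\xi-\xi_{Q_0}\|_{L_2(\{y<4\pi\})}^2\le C\sum_Qo_Q^2 .
\end{equation}
The Sobolev--Poincar\'e inequality on $\hat Q$ gives $o_Q\le C\|\na\xi\|_{L_1(\hat Q)}$. For $y>2\pi$ the function $w$ is comparable to one, and the usual Sobolev inequality applies. This proves the first inequality in (b).

For the second, take $\xi=\curl\varphi$. By (a), $\hat Q$ is covered by a connected family of boundedly many Euclidean discs, whose radii and overlaps are of size comparable to $\delta_Q$. Korn's inequality on these discs bounds $o_Q$ by the $L_2$-norm of $D(\varphi)$ on their union. These unions have bounded overlap.

The same argument applies to a horizontal slab of unit height in $\{y>2\pi\}$, taken over two periods. It shows that $\varphi$ is close in $H^1$ to a rigid motion there. Since $\varphi$ is periodic, the rotation rate of this motion is bounded by the local norm of $D(\varphi)$ as well. Hence $\|\xi\|_{L_2(\{y>2\pi\})}\le C\|D(\varphi)\|$, and \eqref{chain} completes the proof of (b).

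\smallskip\noindent
(c) By Morrey's inequality, the oscillation of $\xi$ on a box $Q$ together with its neighbors is at most $C\delta_Q^{1/2}\|\na\xi\|_4$. By \eqref{tree}, $\delta_Q^{1/2}\le C|I|^{1/4}$, and summing over generations gives the H\"older bound.

If $y\ge2\pi$, or if the box containing $z$ has $\delta_Q\ge\lambda$, take $\tilde z=z$. Otherwise, let $\tilde z$ be the center of the first ancestor $P$ with $\delta_P\ge\lambda$. Then $\delta_P\le C\lambda$, and by \eqref{tree} the oscillations along the chain add up to at most $C\lambda^{1/2}\|\na\xi\|_4$.
\end{proof}

\section{Proof of the higher order energy estimate}\label{app: B}
\noindent
We prove Proposition~\ref{pro: high}. Recall that $\|U\|\le C$, and that $a$, $s$ and $D_t\theta$ are linear in $\na U$, with coefficients that are trigonometric polynomials in $\theta$. Put
\[
\cR=\int\big(|\na U|^3+|U|^6+|\na U|^2+|U|^4\big).
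\]

\smallskip\noindent
\emph{Step 1: the pressure and negligible terms.} The Eulerian derivative $\pa_tv$ is solenoidal, and $p_1=0$ on $\Gamma$. So $\pa_tv$ and $\na p_1$ are orthogonal in $L_2$. From \eqref{strong}, \eqref{q} and $D_t\na\theta=\na D_t\theta-(\na v)^\top\na\theta$, we obtain
\begin{equation}\label{Dt}
\|\na p_1\|^2+\|D_tU\|^2\le C(Z+\cR).
\end{equation}
We call a term \emph{negligible} if it is bounded by $C(Z^{1/2}\cR^{1/2}+\cR)$, and we write $\equiv$ for equality up to such terms. Give $U$ the weight $1$, $\na U$ the weight $2$, and $\na^2U$ and $D_tU$ the weight $3$. By H\"older's inequality and \eqref{Dt}, the integral of a product of these factors with a bounded coefficient is negligible in two cases:
\begin{itemize}
\item there are at least three factors, and the total weight is $6$;
\item there are at least two factors, and the total weight is $5$.
\end{itemize}
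The commutators below are computed from
\[
\na e=n\otimes\na\theta,\qquad\na n=-e\otimes\na\theta,\qquad[D_t,\pa_e]=m\,\pa_n-a_1\pa_e .
\]
Each of them preserves the total weight and creates an additional factor. We write $O_3$ for polynomial expressions of the types $U\,\na U$ and $U^3$.

\smallskip\noindent
\emph{Step 2: interpolation.} Let $W=(s_2,m)$, which vanishes on $\Gamma$. Solving $s_3=\Delta\theta$ for $m$, we can write
\[
W=\mathsf C(a_2,\Delta\theta)+a_1\mathsf c_0
\]
with a constant matrix $\mathsf C$ and a constant vector $\mathsf c_0$. If $a_1=0$, then $W\cdot(a_2,s_3)=Ba\cdot a$. Hence $\mathsf C\xi\cdot\xi\ge c|\xi|^2$. Since $a_2=\psi_{ee}-\frac12\Delta\psi$,
\begin{equation}\label{W}
W=\mathsf C\,\Xi+\psi_{ee}\mathsf c_1+\psi_{en}\mathsf c_2,\qquad\Xi=(-\tfrac12\Delta\psi,\Delta\theta),
\end{equation}
with constant vectors $\mathsf c_1,\mathsf c_2$. In particular, $|\na U|\le C(|\pa_eU|+|W|)$.

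Let $F$ be a component of $\pa_eU$ or of $W$, and let $r\in\{2,3\}$. In $\int|F|^{r-2}F\cdot F$ we remove the derivative from the last factor by parts. There is no boundary term in either case, so
\[
\|\na U\|_r^r\le C\int|U||\na U|^{r-2}\big(|\na^2U|+|U||\na U|\big).
\]
It follows that
\begin{equation}\label{int1}
Y\le C(Z^{1/2}+\Lambda),\qquad\|\na U\|_3^3\le\ve Z+C_\ve\|U\|_6^6 .
\end{equation}
Lemma~\ref{lem: geo}(b), applied to $|U|^2$ and $|U|^3$, gives
\begin{equation}\label{int2}
\Lambda\le C(1+Y),\qquad\|U\|_6^6\le C\Lambda(1+Y).
\end{equation}
Consequently, $\cR$ and every negligible term are bounded by
\begin{equation}\label{negl}
\ve Z+C_\ve(1+\Lambda^2)\quad\text{for every }\ve>0 .
\end{equation}

\smallskip\noindent
\emph{Step 3: tangential derivatives.} Let $Z_e=\|\pa_e\na U\|^2$ and
\[
\bar\psi=\pa_e\psi,\quad\bar\theta=\pa_e\theta,\quad\bar m=\pa_em,\quad\bar a=(a_1(\bar\psi),a_2(\bar\psi),\bar m),\quad\bar s=B\bar a .
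\]
Then $\bar m=0$ on $\Gamma$, and
\begin{equation}\label{comm}
\pa_es=\bar s+O_3,\qquad\Delta\bar\theta=\bar s_3+O_3,\qquad D_t\bar\theta=\bar\psi_{ee}+\bar m+O_3 .
\end{equation}
Let $\xi$ be a linear combination of $\bar\psi$ and $\bar\theta$. We take $\zeta=-\dv(\xi e)$ in \eqref{weak} and integrate $\pa_e$ by parts. The commutators and the term containing $\mathsf Q$ are negligible by the first case of Step 1. The term containing $\sigma$ is negligible by the second case. Thus
\begin{equation}\label{T1}
\int D_t\na\bar\psi\cdot\na\xi\equiv\int\big[\na^2\bar\theta\, e\cdot\na^2\xi\, e-\bar s_1a_1(\xi)-\bar s_2a_2(\xi)\big].
\end{equation}
From the last equation in \eqref{comm}, identity \eqref{ibp} and $\bar m|_\Gamma=0$, we get
\begin{equation}\label{T2}
\int D_t\na\bar\theta\cdot\na\xi\equiv-\int\big[\na^2\bar\psi\, e\cdot\na^2\xi\, e+\bar m\Delta\xi\big].
\end{equation}
For $0<\mu<\frac12$ let
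\[
M_e=\tfrac12\|\na\bar\psi\|^2+\tfrac12\|\na\bar\theta\|^2-\mu\int\na\bar\psi\cdot\na\bar\theta .
\]
We take $\xi=\bar\psi-\mu\bar\theta$ in \eqref{T1} and $\xi=\bar\theta-\mu\bar\psi$ in \eqref{T2}, and add. The terms $\na^2\bar\theta\, e\cdot\na^2\bar\psi\, e$ cancel, and
\begin{align*}
M_e'&\equiv-\int B\bar a\cdot\bar a-\mu\|\na^2\bar\theta\, e\|^2\\
&\quad+\mu\int\big[\bar s_1a_1(\bar\theta)+\bar s_2a_2(\bar\theta)+|\na^2\bar\psi\, e|^2+\bar m\Delta\bar\psi\big].
\end{align*}
Korn's inequality from Lemma~\ref{lem: geo}(b) gives $\|\na^2\bar\psi\|\le C\|\bar a\|$. By \eqref{comm},
\[
\|\na^2\bar\theta\|^2\le C\big(\|\na^2\bar\theta\, e\|^2+\|\bar a\|^2+\cR\big).
\]
Also $Z_e\le C(\|\na^2\bar\psi\|^2+\|\na^2\bar\theta\|^2+\cR)$. Fixing $\mu$ small, we obtain
\begin{equation}\label{tang}
M_e'+cZ_e\le\text{negligible terms}.
\end{equation}

\smallskip\noindent
\emph{Step 4: normal derivatives.} In this step, $\simeq$ denotes equality up to negligible terms and $O(Z_e^{1/2}Z^{1/2})$. Let $\xi$ be a linear combination of $s_2$ and $m$, so that $\xi=0$ on $\Gamma$.

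We have $D_t\Delta\psi=\curl D_tv$. Using \eqref{strong}, $\na^\perp\xi=(\pa_e\xi)n-(\pa_n\xi)e$ and $e\cdot Tn=\frac12s_2$, we find
\[
\int\xi D_t\Delta\psi=-\int\na^\perp\xi\cdot(\dv T-\Delta\theta\na\theta)\simeq\frac12\int\pa_n\xi\,\pa_ns_2 .
\]
Since $D_t\theta=\psi_{ee}+m$,
\[
\int\xi D_t\Delta\theta\equiv-\int\na\xi\cdot\na(\psi_{ee}+m)\simeq-\int\pa_n\xi\,\pa_nm .
\]
Finally, $\psi_{ee}=n\cdot\pa_ev$, and so by \eqref{Dt}
\[
\int\xi D_t\psi_{ee}\equiv-\int\pa_e\xi\;n\cdot D_tv\simeq0 .
\]
The same holds for $\psi_{en}=-e\cdot\pa_ev$.

Let $\tilde W=(\frac14s_2,m)$ and $M_n=\frac12\int W\cdot\tilde W$. These relations and \eqref{W} give
\[
M_n'=\int\tilde W\cdot D_tW\simeq-\int\mathsf C\,\pa_n\tilde W\cdot\pa_n\tilde W\le-c\|\pa_nW\|^2 .
\]
By \eqref{W} we also have $Z\le C(Z_e+\|\pa_nW\|^2+\cR)$. Young's inequality now yields
\begin{equation}\label{norm}
M_n'+cZ\le CZ_e+\text{negligible terms}.
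\end{equation}

\smallskip\noindent
\emph{Step 5: conclusion.} Set $M=1+\Lambda+M_n+C_0M_e$, where $C_0$ is so large that \eqref{tang} absorbs the term $CZ_e$ in \eqref{norm}. By \eqref{W} and \eqref{int2}, $M$ is comparable to $1+Y$. The derivative $\Lambda'$ is negligible, since
\begin{equation}\label{Lp}
|\Lambda'|\le4\|U\|_6^3\,\|D_tU\| .
\end{equation}
Now \eqref{high} follows from \eqref{tang}, \eqref{norm}, \eqref{negl} and \eqref{int1}. Estimate \eqref{high2} follows from \eqref{Dt}, \eqref{negl}, \eqref{Lp} and \eqref{int2}. \qed

\end{document}
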